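# Floer Cohomology of Certain Lifts of Pseudo-Anosov Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the ranks of the Floer cohomology groups of the iterates of certain symplectomorphisms of flat bundles over a surface, up to a controlled error. One of these is a monotone map of a closed four-manifold whose Floer cohomology grows at a transcendental exponential rate, which is impossible on a surface. In higher dimensions and without monotonicity, the growth may be intermediate, its rate may be non-computable, and no algorithm decides whether the rate is positive.

## 1. Introduction

Let $\phi$ be a symplectomorphism of a closed symplectic manifold $(M,\omega)$ with $\pi_2(M)=0$. Its Floer cohomology $HF^*(\phi)$ comes from a complex generated by the fixed points, whose differential counts holomorphic strips. It is a vector space over the Novikov field of $\mathbb Z/2$, and is unchanged by Hamiltonian isotopy (see [Sei4]). The map is *monotone* if, on its mapping torus, the class of $\omega$ is a multiple of the first Chern class of the tangent bundle along the fibres. One may then work over $\mathbb Z/2$, as in [Sei2]. The *Floer-theoretic entropy* ([Fel], [Sm]) is
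$$h(\phi)=\limsup_{n\to\infty}\frac1n\log\max\{1,\dim HF^*(\phi^n)\}.$$

For monotone maps of surfaces these groups are completely known. Seidel [Sei1] treated twists along disjoint curves, and Gautschi [Gau] the algebraically finite classes. Eftekhary [Eft] treated twists along tree patterns, which gave the first pseudo-Anosov examples. Cotton-Clay [CC] settled the general case. It follows that $e^{h(\phi)}$ is the largest dilatation of a pseudo-Anosov component, or $1$ if there is none [Fel]. It is thus an algebraic integer, and an algorithm finds it [BH]. When $h(\phi)=0$ the ranks grow at most linearly.

Much less is known in higher dimensions. Recent work proves exponential growth for Penner-type products of twists ([GWX], [KK]), compares $h$ with topological and categorical entropy ([KK], [Lee]), and studies the iterates of one twist [JYZ]. One would like to know how much of the picture for surfaces survives. The algebraicity of the related categorical entropy was raised in [DHKK].

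We show that algebraicity already fails for monotone maps in dimension four. Without monotonicity, the other two features fail as well. Our maps are lifts of pseudo-Anosov maps of the type considered by Thurston [Th] and Penner [Pen]. As in [Eft], the computation rests on the absence of holomorphic strips between different fixed points of the base.

Let $F$ be a closed surface of genus $>1$ and area $-\chi(F)$. Fix a primitive $\theta$ for the pull-back of its area form to the circle bundle of tangent directions. A symplectomorphism $h$ is *balanced* if $h^*\theta-\theta$ is exact. Balanced maps form a group which meets every mapping class [Sei3].

**Definition 1.1.** A *labelled graph* consists of a finite connected bipartite graph $\Gamma_0$ with at least one edge and vertex classes $A,B$, a symplectic manifold $F$, a symplectomorphism $h_e$ of $F$ for each edge $e$, and a symplectomorphism $c$ commuting with every $h_e$. We require one of the following:

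* **(a)** $F=\mathbb R^{2d}/\mathbb Z^{2d}$, and $c$ and all $h_e$ are affine;
* **(b)** $F$ is a closed surface of genus $>1$, all $h_e$ are balanced, and $c=\mathrm{id}$.

Section 2 builds a surface $\Sigma$ and a map $f$ from $\Gamma_0$. Section 3 lifts $f$ to an $F$-bundle over $\Sigma$ and computes the Floer cohomology of the iterates (Theorem 3.3). Section 4 gives rank bounds for a group of mapping classes in genus two. These are used in Section 5 to prove our main result.

**Theorem 1.2.** *There are a bundle $M$ of genus two surfaces over a surface of genus seven, a symplectic form on $M$ with $[\omega]=-c_1(M)$, and a monotone symplectomorphism $\phi$ of $M$, such that*
$$\lim_{n\to\infty}\big(\dim HF^*(\phi^n)\big)^{1/n}$$
*exists and is transcendental. The map $\phi$ is a composition of fibred Dehn twists, and no symplectomorphism homotopic to it has smaller Floer-theoretic entropy.*

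In particular, the symplectic zeta function $\exp\sum_n\dim HF^*(\phi^n)z^n/n$ of [Fel] need not be algebraic. Section 6 uses torus fibres to prove the following (Theorem 6.3 is more general).

**Theorem 1.3.** *Among symplectomorphisms $\psi$ of closed aspherical symplectic manifolds:*

1. *Every real number $\ge0$ which is the upper limit of a computable sequence of rationals equals $h(\psi)$ for some $\psi$.*
2. *For every rational $0<\alpha<1$ there is a $\psi$ with $\log\dim HF^*(\psi^n)\asymp n^\alpha$ for all large $n$.*
3. *One can effectively associate a map $\psi$ with each register machine, so that $\psi$ has no periodic points if the machine runs forever, and $h(\psi)>0$ if it halts. Hence positivity of $h$ is undecidable.*

Transcendental growth rates were found earlier for rational maps [BDJ] and for random walks on groups (see [BO]). Simulating machines in order to prescribe dynamical invariants goes back to work such as [Mo] and [HM].

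## 2. Appropriate Twist Maps

Attach to each vertex of $\Gamma_0$ as many new leaves as its degree. Call the resulting bipartite graph $\Gamma$, keep the names $A,B$ for its vertex classes, and label the new edges by the identity. Put $G=\pi_1(\Gamma)$.

Take a horizontal annulus $U_v=(\mathbb R/l_v\mathbb Z)\times[0,1]$ for each $v\in A$, and a vertical annulus $U_v=[0,1]\times(\mathbb R/l_v\mathbb Z)$ for each $v\in B$. In $U_v$ choose disjoint unit squares, one for each edge at $v$. If $v\in\Gamma_0$, let the old and new squares alternate. Identify by translation the two squares belonging to each edge, and call the result $\Sigma_0$.

Starting at a corner of an old square, the boundary of $\Sigma_0$ runs along an arm to the next new square. It goes around the leaf annulus there and returns along the same arm to the next corner of the old square. So there is one boundary circle for each old edge. It has twelve corners, and its image in $\Gamma$ is null-homotopic.

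Cap these circles by discs to get $\Sigma$. If $\Gamma_0$ has $r$ edges, then $\chi(\Sigma)=-2r$, and the cores of the annuli cut $\Sigma$ into $r$ twelve-sided faces. The homomorphism $\pi_1(\Sigma_0)\to G$ descends to $\pi_1(\Sigma)$, and defines a $G$-cover $\tilde\Sigma$ to which every annulus lifts homeomorphically. Extend $dx\wedge dy$ over the caps so that the faces have equal area. Rescale it to a form $\omega_\Sigma$ for which each face has area $2$.

Choose a smooth $\zeta:[0,1]\to[0,1]$ with $\zeta(0)=0$, $\zeta(1-y)=1-\zeta(y)$ and $\zeta'>0$ on $(0,1)$, all of whose derivatives vanish at the ends. Define
$$T_A(x,y)=(x+l_v\zeta(y),y)\ \text{ on }U_v,\ v\in A,\qquad T_B(x,y)=(x,y+l_v\zeta(x))\ \text{ on }U_v,\ v\in B,$$
and extend each by the identity. Put $f=T_B\circ T_A$. This is a linked twist map, as in [Dev]. Twisting in all the lifted annuli gives a lift $\tilde f$ which commutes with $G$.

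If $f^n(x)=x$, then $\tilde f^n\tilde x=g\tilde x$ for some $g\in G$. We call the conjugacy class of $g$ the *class* of $x$.

An *$n$-walk* is a closed walk in $\Gamma$ with a marked initial vertex and $2n$ steps, each of which either pauses or crosses an edge. Odd steps may cross only from $B$ to $A$, and even steps only from $A$ to $B$. For a conjugacy class $\sigma$ of $G$, let $\nu_n(\sigma)$ be the number of $n$-walks in the free homotopy class $\sigma$.

For any map $\phi$, write $\Omega_\phi$ for the space of paths with $\gamma(t)=\phi(\gamma(t+1))$. Two fixed points lie in the same component exactly when they are Nielsen equivalent.

**Proposition 2.1.** *If $\sigma\ne1$, then $f^n$ has exactly $\nu_n(\sigma)$ fixed points of class $\sigma$. They are nondegenerate, of index $-1$. Each is the only fixed point in its component of $\Omega_{f^n}$, and this component is weakly contractible.*

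*Proof.* Suppose that the orbit of a fixed point never lies in the interior of a horizontal annulus when $T_A$ is applied. Then it is an orbit of $T_B$, and its class is trivial. The same holds with $A$ and $B$ exchanged.

So at a point of nontrivial class, $Df^n$ is a product of matrices $\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$ with $s\ge0$, in which both kinds occur with $s>0$. Its trace exceeds $2$. The point is therefore nondegenerate of index $-1$, and it lies in the interior of $\Sigma_0$.

We count these points with the Reidemeister trace formula [Ji]. It says that the sum of the indices in the class $\sigma$ is the coefficient of $\sigma$ in the alternating trace of $\tilde f^n$ on the $\mathbb ZG$-complex $C_*(\tilde\Sigma_0)$.

The surface $\Sigma_0$ is homotopy equivalent to $\Gamma$ with a loop attached at each vertex. Thus $C_*(\tilde\Sigma_0)$ is homotopy equivalent to the sum of $C_*(\tilde\Gamma)$ and the free module $H_1(\tilde\Sigma_0)$ on the lifted cores, placed in degree one. The first summand is a free resolution of $\mathbb Z$. The corresponding diagonal block of $\tilde f^n$ is therefore homotopic to the identity, and contributes only to the trivial class.

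On the second summand, $T_A$ fixes the horizontal cores and adds to each vertical core the sum of its neighbours. The map $T_B$ does the reverse. Hence the coefficient of $\sigma$ in the trace on this summand is $\nu_n(\sigma)$, which proves the count.

Finally we use Thurston's construction [Th]. The cores fill $\Sigma$ without bigons, and all crossings have the same sign. So $\Sigma$ has a translation structure in which the two multitwists are isotopic to affine twists in the horizontal and vertical cylinders. These affine twists fix the boundaries of the cylinders, which contain the singular points. Their composition $f_0$ is pseudo-Anosov, and its derivative has trace $>2$.

The singular points thus have trivial class, and all other fixed points of $f_0^n$ have index $-1$. Distinct fixed points of a pseudo-Anosov map are Nielsen inequivalent (see [CC]). So each Nielsen class over $\sigma$ has index $0$ or $-1$, and contains at most one fixed point of $f^n$.

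The component of $\Omega_{f^n}$ through a fixed point is aspherical, and its fundamental group is the subgroup of $\pi_1(\Sigma)$ fixed by $f^n$. This subgroup is trivial, since a pseudo-Anosov map of a closed surface preserves no nontrivial conjugacy class. ∎

For the trivial class we use a Crofton argument, as in [CGG] and [KK].

**Lemma 2.2.** *There is a constant $C$ such that, for every $n\geq1$, some Hamiltonian perturbation of $f^n$ is nondegenerate and has at most $C^n$ fixed points.*

*Proof.* Choose Hamiltonian diffeomorphisms $k_s$, with $s$ in a closed ball $\mathbb B$, such that $s\mapsto k_s(y)$ is a submersion for each $y$. Then $(s,y)\mapsto(k_sy,y)$ is a submersion from $\mathbb B\times\Sigma$ to $\Sigma\times\Sigma$. Let $Z$ be the preimage of the graph of $f^n$. By the coarea formula, the volume of $Z$ is at most a constant times the area of this graph, which grows at most exponentially.

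The fibre of $Z\to\mathbb B$ over $s$ is identified with the fixed set of $k_sf^n$. By Sard's theorem and the area formula, some regular fibre has at most $\mathrm{vol}(Z)/\mathrm{vol}(\mathbb B)$ points. ∎

## 3. Holomorphic Strips

Give an edge the label $h_e$ when it is crossed from $A$ to $B$, and $h_e^{-1}$ otherwise. For $g\in G$, let $h_g$ be the composition of the labels along $g$, applied in the order in which they are met. Let $g$ act on $\tilde\Sigma\times F$ by $(x,u)\mapsto(gx,h_g^{-1}u)$, and put
$$M=(\tilde\Sigma\times F)/G,\qquad\omega=\omega_\Sigma+\omega_F,\qquad\phi[x,u]=[\tilde fx,cu].$$
The manifold $M$ is closed and aspherical. When $c=\mathrm{id}$, the map $\phi$ is a composition of fibred twists along the hypersurfaces (core)$\,\times F$. Over a fixed point of $f^n$ of class $\sigma=[g]$, the map $\phi^n$ acts on the fibre by $c^nh_g$. We write this as $c^nh_\sigma$; it is defined up to conjugacy.

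**Lemma 3.1.** *In case (b), $[\omega]=-c_1(M)$ and $\phi$ is monotone.*

*Proof.* Consider a flat surface bundle over a graph, with balanced holonomy. The forms $\theta$ patch together to a primitive of the vertical area form on the bundle of vertical directions. By the Gysin sequence, the class of the vertical area form is a multiple of the vertical Chern class, and restriction to a fibre shows that the multiple is $-1$.

The mapping torus of $\phi$ is a flat $F$-bundle over that of $f$, with holonomy factoring through $G$. So this applies to $\omega_F$. It remains to see that $f$ is balanced for some primitive $\theta$ on the circle bundle of $\Sigma$.

If a combination of cores bounds a chain $E$, the Gauss–Bonnet formula shows that the integral of $\theta$ over its tangent lift is $\omega_\Sigma(E)+e(E)$, where $e$ is the Euler measure. This is zero, since each face has area $2$ and Euler measure $1-12/4=-2$. We may therefore add a closed form to $\theta$ so that it integrates to zero over the tangent lift of every core.

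By the symmetry of $\zeta$, a twist changes the integral of $\theta$ over the lift of a crossing arc by plus or minus its integral over the lift of the core. So $T_A$ and $T_B$ are balanced. ∎

We also need Poźniak's theorem [Poz]. Suppose that the fixed points in a component of $\Omega_h$ form a connected manifold $Z$ along which the graph of $h$ meets the diagonal cleanly, and that the action form is exact on that component. Then the component contributes $H^*(Z;\mathbb Z/2)$.

**Lemma 3.2.** *If $h$ is an affine symplectomorphism of a torus, then $\dim HF^*(h)=\dim H^*(\mathrm{Fix}(h);\mathbb Z/2)$. The action form is exact on every component of $\Omega_h$ which contains a fixed point.*

*Proof.* The fixed set is a disjoint union of tori, and the intersection is clean. A lift of $h$ which fixes two points fixes the segment between them, so different tori lie in different components of $\Omega_h$. The fundamental group of such a component is the lattice of invariant vectors, which is carried by the fixed torus. Hence the action form is exact there, and Poźniak's theorem applies. ∎

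**Theorem 3.3.** *For every labelled graph and every $n\geq1$,*
$$\dim HF^*(\phi^n)=\sum_{\sigma\ne1}\nu_n(\sigma)\dim HF^*(c^nh_\sigma)+\epsilon_n,\qquad0\le\epsilon_n\le C^n\dim HF^*(c^n),$$
*where $C$ depends only on $\Gamma_0$.*

*Proof.* Floer cohomology splits over the components of $\Omega_{\phi^n}$, and each summand is invariant under Hamiltonian isotopy. Let $\epsilon_n$ be the rank of the part lying over the trivial class.

Lift the perturbation of Lemma 2.2 to $M$ by pulling back its Hamiltonian. The fixed points over the trivial class then form at most $C^n$ clean copies of $\mathrm{Fix}(c^n)$. Perturbing each copy by a perfect Morse function gives the bound on $\epsilon_n$.

Now let $x$ be a fixed point of $f^n$ of class $\sigma\ne1$, and put $h=c^nh_\sigma$. Let $\Omega_x\subset\Omega_{\phi^n}$ be the part lying over the component of $x$. By Proposition 2.1 it is enough to show that $\Omega_x$ contributes $HF^*(h)$. The same proposition shows that the inclusion $\Omega_h\to\Omega_x$ is a weak equivalence. Near the fibre over $x$, the map $\phi^n$ is $f^n\times h$.

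Choose a twisted-periodic family $J_t$ of compatible almost complex structures which preserves the horizontal and vertical distributions, makes the projection to $\Sigma$ holomorphic, and is a product near this fibre. Choose functions $H_i\to0$ on $F$ whose time-one maps $k_i$ make $k_ih$ nondegenerate. Extend them to $M$ by a cut-off function on $\Sigma$ which equals $1$ near $x$.

For the perturbed maps, choose families $J^i_t\to J_t$ which are products on a fixed neighbourhood $V$ of the fibre. Take the $F$-component to be regular, and $J^i_t$ to be generic outside $V$. For large $i$, the generators in $\Omega_x$ are $\{x\}\times\mathrm{Fix}(k_ih)$.

The strips of index one between these generators have energy bounded independently of $i$. Indeed, on the relevant components the action form is exact in case (a), and proportional to the index class in case (b). The actions and indices of the generators stay bounded, because the generators approach the compact set $\mathrm{Fix}(h)$.

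We claim that, for large $i$, these strips map $\mathbb R\times[0,1]$ into $V$. Otherwise, translate a sequence of offending strips and pass to a limit, which is possible because there is no bubbling. The limit is a $J_t$-holomorphic strip of finite energy in $\Omega_x$ which does not lie in the fibre over $x$. Its projection is a holomorphic strip of finite energy for $f^n$, and must converge to $x$ at both ends. The component of $x$ is simply connected, so the projection has energy zero and is constant. This is a contradiction.

In $V$ the equation splits, and the component in $\Sigma$ is constant for the same reason. The linearized operator is the sum of the operator for the component in $F$ and an invertible operator. So the strips are regular, and the complex is that of $k_ih$. ∎

## 4. Rank Bounds in the Fibre

Let $S$ be the torus $\mathbb R^2/\mathbb Z^2$ punctured at $p=(0,0)$ and $q=(\frac12,\frac12)$. Let $\delta_1,\delta_2,\delta_3,\delta_4$ be the circles $y=\frac14$, $x=\frac14$, $y=-\frac14$, $x=-\frac14$. Put $\delta_o=\delta_1+\delta_3$ and $\delta_e=\delta_2+\delta_4$. Indices are taken modulo $4$.

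Consider the four straight arcs from $p$ to $q$, numbered clockwise so that $\delta_i$ crosses arcs $i$ and $i+1$. Let $X$ be a multicurve, and let $d_i$ be its intersection numbers with these arcs. Let $H$ be the sum of its intersection numbers with the horizontal loops based at $p$ and at $q$, and let $V$ be the same sum for the vertical loops.

The arcs cut $S$ into two quadrilaterals, whose diagonals are these four loops. The flip rule for intersection numbers [FG] gives $H+V=2\max(d_1+d_3,d_2+d_4)$. Hence
$$y_i:=d_i-\tfrac H2,\qquad\mu:=\max(y_1+y_3,\,y_2+y_4)\qquad\text{satisfy}\qquad d_i-\tfrac V2=y_i-\mu.$$

The horizontal loops cut $S$ into annuli around $\delta_1$ and $\delta_3$. In the annulus around $\delta_i$, the multicurve has $w_i=i(X,\delta_i)$ arcs which go across, and $H/2-w_i$ arcs which turn back. Each of the latter meets arcs $i$ and $i+1$ once. The former meet them $|s_i\mp w_i/2|$ times, where $s_i$ is a twisting number. The vertical annuli are similar. Therefore
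$$\big(|s_i-\tfrac{w_i}2|-w_i,\ |s_i+\tfrac{w_i}2|-w_i\big)=\begin{cases}(y_i,\,y_{i+1})&i\text{ odd},\\(y_i-\mu,\,y_{i+1}-\mu)&i\text{ even}.\end{cases}\tag{1}$$
If $(\mathsf u,\mathsf v)$ denotes the pair in (1), then
$$w_i=2\max(\mathsf u,\mathsf v,0)-\mathsf u-\mathsf v.\tag{2}$$
Moreover $|s_i|\le3w_i/2$ if one entry of the pair is $\le0$, and $s_i=(\mathsf v-\mathsf u)/2$ if both are.

Let $\tau_i$ be the twist along $\delta_i$ which replaces $s_i$ by $s_i+w_i$. It does not change $w_i$, $w_{i+2}$ or $s_{i+2}$. All of this extends to measured laminations by homogeneity and continuity. Rotation by a right angle about $p$ shifts the indices by one.

Fix a large even number $N\ge100$. Let $\Pi=\mathbb Z^2*\mathbb Z$ act through
$$u_1=\tau_1^N,\qquad u_3=\tau_3^N,\qquad v=(\tau_2\tau_4)^N.$$
The letters $a$ and $b$ will always denote nontrivial elements $u_1^mu_3^{m'}$ and $v^k$ of the two factors. Put
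$$W=w_1+w_3,\quad D=|w_1-w_3|,\quad W'=w_2+w_4,\quad D'=|w_2-w_4|,$$
and define two cones of laminations:
$$\mathcal C=\{W>0;\ |s_1|,|s_3|,D\le W/20\},\qquad\mathcal C'=\{W'>0;\ |s_2|\le\tfrac32w_2,\ |s_4|\le\tfrac32w_4,\ D'\le2W'/N\}.$$
Note that $\delta_e\in\mathcal C$ and $\delta_1,\delta_o\in\mathcal C'$. By (1) and (2) we have $W'\le\mathrm{const}\cdot W$ on $\mathcal C$, so $\mathcal C$ is projectively compact.

**Lemma 4.1.** *We have $a\mathcal C\subset\mathcal C'$ and $b\mathcal C'\subset\mathcal C$. Put $\iota=1$ if $mm'<0$, and $\iota=0$ otherwise. For $X\in\mathcal C$,*
$$W'(aX)=2N(|m|w_1+|m'|w_3)+2\iota(D-W)+o(a,X),\qquad D'(aX)=\iota W+(1-\iota)D.$$
*For $X\in\mathcal C'$,*
$$W(bX)=2N|k|W'+o(b,X),\qquad D(bX)=D'.$$
*The coordinates on the right are those of $X$. The terms $o$ change sign when $a$ or $b$ is replaced by its inverse.*

*Proof.* By symmetry assume $m\ne0$, and let $\varepsilon$ be its sign. Put $S_1=s_1+Nmw_1$ and $S_3=s_3+Nm'w_3$. Then $|S_1|=N|m|w_1+\varepsilon s_1\ge NW/3$, and similarly for $S_3$ if $m'\neq0$. For $aX$, formula (1) gives
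$$y_1,y_2=|S_1|-w_1\mp\varepsilon w_1/2.$$
We find $w_2,w_4$ from (2) in three cases.

**1)** $mm'>0$. Here $y_3,y_4=|S_3|-w_3\mp\varepsilon w_3/2$ and $\mu=|S_1|+|S_3|-W/2$. All $y_i\le\mu$, so
$$w_2,w_4=|S_1|+|S_3|\mp\varepsilon(w_1-w_3)/2.$$

**2)** $mm'<0$. Here $y_3,y_4=|S_3|-w_3\pm\varepsilon w_3/2$ and $\mu=|S_1|+|S_3|-W+D/2$. All $y_i\le\mu$, so
$$w_2,w_4=|S_1|+|S_3|-W+D\mp\varepsilon W/2.$$

**3)** $m'=0$. Here $y_3,y_4=\mp s_3-w_3/2$ and $\mu=|S_1|-W/2+\varepsilon s_3$. The larger of $y_1,y_2$ exceeds $\mu$ by $w_3/2-\varepsilon s_3>0$. The other three $y_i$ are below $\mu$, so
$$w_2,w_4=|S_1|+\varepsilon s_3\mp\varepsilon(w_1-w_3)/2.$$

This proves the formulas for $a$. In each case $W'(aX)\ge NW/2$ and $D'(aX)\le W$, and each of the two even pairs in (1) has an entry $\le0$. So $aX\in\mathcal C'$.

For $b$, apply case 1) with the indices shifted. That computation only requires the two twisted coordinates $S_i=s_i+Nkw_i$ to have the same sign and to satisfy $|S_i|\ge w_i/2$. It gives the stated formulas, and $W(bX)\ge N|k|W'$. Both entries of each new pair are $\le0$, so the new twisting numbers satisfy
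$$2|s_i|\le\big||S_2|-|S_4|\big|+D'+W'/2\le N|k|D'+3W'\le5|k|W'.$$
Hence $|s_i|\le W(bX)/20$, and also $D(bX)\le W(bX)/20$. ∎

Let $F$ be a double cover of the torus, branched at $p$ and $q$, in which $\delta_1$ has connected preimage. Its genus is two. Since $N$ is even, the generators lift to multitwists. This gives a homomorphism $g\mapsto\hat g$ from $\Pi$ to the mapping class group of $F$. We write $HF^*(\hat g)$ for the Floer cohomology of a monotone representative, which depends only on $\hat g$ [Sei2].

Put $|X|=i(X,\delta_o+\delta_e)$ and $\|g\|=\max_{X\ne0}|gX|/|X|$. This norm is submultiplicative. Below, $C$ denotes constants which may depend on $N$.

**Lemma 4.2.** *Let $N$ be large. If $g\in\Pi$ is not conjugate into a factor, then $g$ and $\hat g$ are pseudo-Anosov, and $\dim HF^*(\hat g)\le C\|g\|$. If a word of length $k$ is conjugate into a factor, the corresponding rank is at most $C(k+1)$.*

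*Proof.* For a multitwist $t=\prod\tau_j^{n_j}$, Ivanov's inequality [Iv, Lemma 4.2] says that
$$i(tX,Y)\ge\sum(|n_j|-2)\,i(X,\delta_j)\,i(\delta_j,Y)-i(X,Y).$$
Taking $Y=\delta_e$ for $a$, and $Y=\delta_o$ for $b$, we get
$$|aX|+|bX|\ge2(N-2)\big(\min(w_1,w_3)+W'\big)-2|X|.$$
Each of $\delta_1,\delta_3$ fills $S$ together with $\delta_e$. So $\min(w_1,w_3)+W'$ is at least a fixed positive multiple of $|X|$. For large $N$ it follows that $|aX|+|bX|>2|X|$ for all $a$, $b$ and $X\ne0$.

Suppose that a cyclically reduced $g$ involving both factors had a periodic curve. Applying its syllables one at a time would give a periodic sequence of curves. At a term $X$ of maximal norm, the two neighbours have the form $aX$ and $bX$, which is impossible. So $g$ is pseudo-Anosov, with dilatation $\lambda\le\|g\|$. Its lift $\hat g$ is pseudo-Anosov with the same dilatation.

By [CC], $\dim HF^*(\hat g)$ is the sum of the absolute values of the indices of the fixed points of the pseudo-Anosov representative. These indices are bounded in terms of the genus. The map has an invariant train track with a bounded number of branches, whose transition matrix has spectral radius $\lambda$ [BH]. The number of fixed points is at most the trace of this matrix plus a constant, and so at most $C\lambda$.

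In the remaining case, $\hat g$ is conjugate to a multitwist with exponents at most $Nk$. Its rank is bounded linearly in the exponents, by [Sei1] and [Gau]. ∎

Call $g$ *alternating* if $g=b_ja_j\cdots b_1a_1$ with $j\ge1$. Such an element maps $\mathcal C$ to itself. The multicurves $\delta_e$ and $v\delta_o$ lie in $\mathcal C$ and together fill $S$. For any filling system $Z$, compactness gives $i(X,Y)\le C\,i(X,Z)\,i(Y,Z)$. Apply this with $Z=\delta_e+v\delta_o$ and $Y=g^{-1}(\delta_o+\delta_e)$ to get
$$\|g\|\le C\big(W(g\delta_e)+W(gv\delta_o)\big)\qquad\text{for alternating }g.\tag{3}$$

For a lower bound, we find fixed points where a flat cylinder crosses its image. Crossings of rectangles are used in a similar way in [AFT].

**Lemma 4.3.** *There is an $R$ with the following property. If $g$ is alternating and $h=u_1^Rgv$, then the pseudo-Anosov representative of $\hat h$ has at least $W(gv\delta_1)/2$ regular fixed points.*

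*Proof.* By Lemma 4.1, both $gvu_1^R$ and $h^{-1}$ map $\mathcal C$ into itself. So the attracting lamination of $h$ lies in $u_1^R\mathcal C$, and the repelling one lies in $\mathcal C$. The cone $\mathcal C$ is projectively compact, and all its laminations cross $\delta_1$. Hence the relative twisting of the two laminations about $\delta_1$ is at least $RN-C$, uniformly in $g$.

We use the following fact [Raf, §3]. If the relative twisting of the two foliations about a curve is large, then the curve is the core of a flat cylinder. Rescale the foliations so that the core makes equal angles with them. The modulus of the cylinder then tends to infinity with the twisting.

So, for large $R$, the preimage of $\delta_1$ in $F$ is the core of an open flat cylinder $Z$ of modulus $>1$. In coordinates along the foliations, a lift of $Z$ is a strip $E=\{|x-y|<d\}$, with deck translation $T=(\ell,\ell)$ and $d>\ell$.

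The cores of $Z$ and $\hat h(Z)$ are straight and not parallel, so they are in minimal position. Thus $Z\cap\hat h(Z)$ consists of disjoint parallelograms, and their number is
$$2\,i(\delta_1,h\delta_1)=2w_1(gv\delta_1)\ge W(gv\delta_1)/2.$$

Fix one parallelogram, and choose a lift of $\hat h$ which makes the image of $E$ cross $E$ over it. Developing this lift gives an affine map $L$ of the plane with linear part $\pm\mathrm{diag}(\lambda,\lambda^{-1})$. It agrees with the lift at every point of $E\cap L^{-1}(E)$. We have $\lambda\ge3$ by the estimates in the proof of Lemma 4.1.

Let $z_j$ be the fixed point of $T^jL$. The values of $x-y$ at the points $z_j$ form an arithmetic progression, whose step has size
$$\ell\Big(\frac{\lambda+1}{\lambda-1}\Big)^{\pm1}\le2\ell<2d.$$
So some $z_j$ lies in $E$. Then $Lz_j=T^{-j}z_j$ lies in $E$ too, and $z_j$ projects to a fixed point in the chosen parallelogram. ∎

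## 5. Main Theorem

We prove Theorem 1.2 by summing the bounds of Section 4 over all words in the six letters $u_1^{\pm1},u_3^{\pm1},v^{\pm1}$. Put
$$r_k=\sum_{\text{words }g\text{ of length }k}\dim HF^*(\hat g).$$

**Proposition 5.1.** *For every sufficiently large even $N$, the limit $t=\lim r_k^{1/k}$ exists, exceeds $N$, and is transcendental.*

*Proof.* **Step 1: counting words.** We recall the standard calculation for walks on a free product [Wo, §9]. Let $\Phi(g)$ be the generating function in $z$ for the words which represent $g$. All the series in this step converge for $0<z<1/6$.

Let $\Phi_1$ and $\Phi_2$ count the first returns to $1$ which start with a letter of $\mathbb Z^2$ and of $\mathbb Z$ respectively. Put $\xi=z/(1-\Phi_2)$ and $\eta=z/(1-\Phi_1)$. Let $K_a(\xi)$ count the walks from $0$ to $a$ in $\mathbb Z^2$, and let
$$K=K_0(\xi)=\sum_j\binom{2j}j^2\xi^{2j}.$$

A word representing an element of $\mathbb Z^2$ is a walk in $\mathbb Z^2$ with excursions inserted at its vertices. So $\Phi(a)=K_a(\xi)/(1-\Phi_2)$, and the same holds for the identity. In particular $4\xi<1$.

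Write $\eta=\rho/(1+\rho^2)$ with $0<\rho<1$. Then the walks from $0$ to $k$ in $\mathbb Z$ are counted by $\rho^{|k|}(1+\rho^2)/(1-\rho^2)$. The first passages from $1$ to $a$ and to $v^k$ in $\Pi$ are therefore counted by
$$p(a)=K_a(\xi)/K,\qquad p(v^k)=\rho^{|k|}.$$
Every initial segment of a reduced expression is a cut point of the Cayley graph. Hence $\Phi(g)$ equals $\Phi(1)$ times the product of $p$ over the syllables of $g$.

Finally, $\Phi_2=2z\rho$. Computing $z\Phi(1)$ from each of the two factors gives the second of the relations
$$\frac1\xi=\frac1z-2\rho,\qquad\xi K=\frac\rho{1-\rho^2}.\tag{4}$$

Put $y=\sqrt{1-4\xi}$. The walks in $\mathbb Z^2$ which end at a point with first coordinate $m$ are counted by $y^{-1}\big(\frac{1-y}{1+y}\big)^{|m|}$. Summing, and using inclusion–exclusion for $\alpha_2$, we obtain
$$\alpha_0:=\sum_ap(a)=\frac1{Ky^2}-1,\qquad\alpha_1:=\sum_ap(a)(|m|+|m'|)=\frac{1-y^2}{Ky^3},$$
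$$\alpha_2:=\sum_{mm'<0}p(a)=\frac1{2K}\Big(\frac1{y^2}-\frac2y+K\Big),$$
$$\beta_0:=\sum_bp(b)=\frac{2\rho}{1-\rho},\qquad\beta_1:=\sum_bp(b)|k|=\frac{2\rho}{(1-\rho)^2}.$$

**Step 2: averaging.** The weights $p$ are unchanged by inversion and by the exchange of $m$ and $m'$. So the terms $o$ of Lemma 4.1 cancel, and for $X\in\mathcal C$,
$$\sum_{a,b}p(a)p(b)\binom{W}{D}(baX)=Q\binom WD(X),\qquad Q=\begin{pmatrix}2N\beta_1&0\\0&\beta_0\end{pmatrix}\begin{pmatrix}N\alpha_1-2\alpha_2&2\alpha_2\\\alpha_2&\alpha_0-\alpha_2\end{pmatrix}.$$
Since $baX\in\mathcal C$, this identity can be iterated. Let $\mathcal W_k$ be the set of words of length $k$ whose product is alternating. Then
$$\sum_{g\in\mathcal W_k}W(gX)=P_kW(X)+P'_kD(X),\qquad\sum_k(P_k,P_k')z^k=\Phi(1)\,(1,0)\sum_{j\ge1}Q^j.\tag{5}$$

The entries of $Q$ are nonzero power series in $z$ with nonnegative coefficients, and they vanish at $z=0$. At $z=1/N$ the upper left entry is at least $2N\cdot2z\cdot(N-2)\cdot4z>1$. So there is a unique $t>N$ such that $Q$ has spectral radius $1$ at $z=1/t$. Both series in (5) have radius of convergence $1/t$, and
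$$\det(I-Q)=0\qquad\text{at }z=1/t.\tag{6}$$

Concatenation embeds $\mathcal W_l\times\mathcal W_k$ in $\mathcal W_{k+l}$. Taking $X=\delta_e$, for which $D=0$, we deduce from (5) that $P_{k+l}\ge P_kP_l$. As $P_k>0$ for $k\ge2$, it follows that $P_k^{1/k}\to t$.

Lemma 4.3 and (5) give $r_{k+R+1}\ge\frac12P_kW(v\delta_1)$. In the other direction, any word can be made alternating by adding at most one letter at each end, and this changes its norm by a bounded factor. So Lemma 4.2, (3) and (5) give
$$r_k\le C\sum_{i=0}^2(P_{k+i}+P'_{k+i})+C(k+1)6^k.$$
Thus $r_k^{1/k}\to t$.

**Step 3: transcendence.** Suppose that $t$ is algebraic. At $z=1/t$, the relations (4) become
$$\xi=\frac{1-y^2}4,\qquad\rho=\frac t2-\frac2{1-y^2},\qquad K=\frac{\rho}{\xi(1-\rho^2)}.$$
Substituting these turns $\det(I-Q)$ into a rational function of $y$ with algebraic coefficients.

This rational function is not zero. At $y=0$ we have $\rho=t/2-2>1$, so $K,\beta_0,\beta_1$ are finite and nonzero there. Moreover,
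$$\alpha_1\sim\frac1{Ky^3},\qquad\alpha_0-\alpha_2\sim\frac1{2Ky^2},\qquad\alpha_2=O(y^{-2}).$$
Hence $\det(I-Q)\sim N^2\beta_0\beta_1K^{-2}y^{-5}$ as $y\to0$.

By (6), the actual value of $y$ is a zero of this rational function, so it is algebraic. Then $\xi\in(0,\frac14)$ and $K_0(\xi)$ are algebraic too. But
$$K_0(\xi)=\frac2\pi\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{1-16\xi^2\sin^2\vartheta}}.$$
Schneider's theorem [Sch] says that a nonzero period of a holomorphic differential on an elliptic curve, both defined over $\overline{\mathbb Q}$, is not an algebraic multiple of $\pi$. This is a contradiction. ∎

*Proof of Theorem 1.2.* Let $\Gamma_0$ have two vertices and six edges. Label the edges by balanced representatives of the lifts of the six letters. Then $\Sigma$ has genus seven, and $\phi$ is monotone by Lemma 3.1.

Let $\Gamma'$ be obtained from $\Gamma$ by merging the six old edges into one. Let $q_{n,k}$ be the number of $n$-walks in $\Gamma'$ which cross this edge $k$ times, and put $q_n(x)=\sum_kq_{n,k}x^k$. The set of letters is closed under inversion. So the $6^k$ lifts of such a walk to $\Gamma$ realize each word of length $k$ exactly once. By Theorem 3.3,
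$$\Big|\dim HF^*(\phi^n)-\sum_kq_{n,k}r_k\Big|\le C_0^n,\tag{7}$$
where $C_0$ bounds the contributions of the trivial class and **does not depend on $N$**.

Give the merged edge the weight $x>0$. The largest eigenvalue $\kappa$ of the adjacency matrix of $\Gamma'$ satisfies $\kappa-6/\kappa=x$. If $E$ is the off-diagonal block of that matrix, then $q_n(x)$ is the trace of the $n$-th power of the primitive matrix
$$\begin{pmatrix}I&0\\E^T&I\end{pmatrix}\begin{pmatrix}I&E\\0&I\end{pmatrix}.$$
Hence $q_n(x)^{1/n}\to\Lambda(x)$, where $\Lambda>1$ and $\Lambda+\Lambda^{-1}=2+\kappa^2$. The function $\Lambda$ is continuous, increasing and unbounded. Its value is algebraic exactly when $x$ is.

Only even $k$ occur in (7), and $r_k>0$ for these. By Proposition 5.1, for each small $\varepsilon>0$ the sum in (7) lies between positive constant multiples of $q_n(t-\varepsilon)$ and $q_n(t+\varepsilon)$. Choose $N$ so large that $\Lambda(t)>C_0$. Then $(\dim HF^*(\phi^n))^{1/n}$ converges to the transcendental number $\Lambda(t)$.

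Our lower bound counted only regular fixed points of pseudo-Anosov maps of fibres. These are distinct essential Nielsen classes of the fibre maps. They remain distinct and essential in $M$, because $\Omega_h\to\Omega_x$ is a weak equivalence and $x$ has index $-1$. So the Nielsen numbers of $\phi^n$ grow at the same rate. They bound $\dim HF^*(\psi^n)$ from below for every symplectomorphism $\psi$ homotopic to $\phi$. ∎

## 6. Torus Fibres

With a torus fibre, an irrational translation removes every walk which pauses or turns back. Let $\mathcal D$ be a finite connected directed graph. Label its arrows by affine symplectomorphisms of a torus $F=F'\times T^2$ which are products of a map of $F'$ and a translation of $T^2$. For a closed directed path $w$ with a marked initial arrow, let $h_w$ be the composition of its labels.

**Proposition 6.1.** *There is a symplectomorphism $\phi$ of an $F$-bundle over a closed surface of genus $>1$ such that*
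$$\dim HF^*(\phi^n)=\sum_{w\text{ of length }n}\dim H^*(\mathrm{Fix}(h_w);\mathbb Z/2).$$
*If the sum is zero, then $\phi^n$ has no fixed points.*

*Proof.* Let $\Gamma_0$ be the subdivision of $\mathcal D$, where $B$ is the set of vertices and $A$ the set of midpoints. Choose a translation $\vartheta$ of $T^2$ such that no nonzero multiple of it lies in the group generated by the given translations. In the forward direction, label the first half of each arrow by $\vartheta$ composed with the given label, and the second half by $\vartheta$. Let $c=\vartheta^{-2}$.

Let $\ell(\sigma)$ be the number of forward crossings of half-arrows minus the number of backward crossings, along a loop in the class $\sigma$. The map $c^nh_\sigma$ translates $T^2$ nontrivially unless $\ell(\sigma)=2n$. An $n$-walk has $\ell=2n$ exactly when it moves forward at every step. In that case it is a closed directed path $w$, and $c^nh_\sigma=h_w$. Now apply Proposition 2.1, Lemma 3.2 and Theorem 3.3. ∎

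A *counter automaton* is a finite connected directed graph together with finitely many integer counters. Each arrow first *tests* some of the counters, and then adds fixed integers to the counters. A path is *valid*, from given initial values, if every counter is zero whenever it is tested. A closed path is *feasible* if it is valid from some initial values and restores them. We single out a counter $H$, and write $\mathrm{osc}(w)$ for the difference between its largest and smallest values along $w$.

**Proposition 6.2.** *Let $\lambda>1$ be an eigenvalue of a symmetric matrix $L\in SL_2(\mathbb Z)$. A counter automaton can be labelled as above so that $\mathrm{Fix}(h_w)\neq\emptyset$ exactly when $w$ is feasible. For a feasible path of length $n$,*
$$\lambda^{2\,\mathrm{osc}(w)}\le\dim H^*(\mathrm{Fix}(h_w);\mathbb Z/2)\le Cn^C\lambda^{2\,\mathrm{osc}(w)}.$$

*Proof.* For each counter take a torus $T^3$. Let a test, and the addition of $\varepsilon$, act respectively by
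$$(x,y,z)\mapsto(x,\,y+x,\,z),\qquad(x,y,z)\mapsto(x+\varepsilon\sqrt2,\,y,\,z+\varepsilon y).$$
A fixed point of the composition along $w$ forces the total increment to be zero. Assume that it is. Let $a_j$ be the sum of the increments preceding the $j$-th test, and put $\mathsf s_i=\sum_ja_j^i$. The composition is
$$(x,y,z)\mapsto\big(x,\ y+\mathsf s_0x+\sqrt2\,\mathsf s_1,\ z-\mathsf s_1x-\sqrt2\,\mathsf s_2\big).$$

If it has a fixed point, then eliminating $x$ gives $\sqrt2(\mathsf s_0\mathsf s_2-\mathsf s_1^2)\in\mathbb Z$. So $\mathsf s_0\mathsf s_2=\mathsf s_1^2$, and all the $a_j$ are equal. Conversely, if they all equal $a$, then $x=-a\sqrt2$ gives fixed points. This is exactly the condition of feasibility for the given counter.

Make these maps symplectic on $T^3\times T^3$ by letting the inverse transposes of their linear parts act on the second factor. The linear part along $w$ has entries of size $O(n^2)$. The number of components of the fixed set is bounded by a nonzero minor of the linear part minus the identity, so it is polynomially bounded.

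Take one more factor $T^2\times T^2$. Let an arrow which adds $\varepsilon$ to $H$ act on it by
$$(x,y)\mapsto(L^\varepsilon x,\,L^{-\varepsilon}(y+x)).$$
Along a feasible path the composition is $(x,y)\mapsto(x,y+Ex)$. Here $E=\sum_iL^{2H_i}$, where $H_i$ is the increment of $H$ before step $i$. The fixed set consists of $\det E$ two-dimensional tori, and
$$\det E=\Big(\sum_i\lambda^{2H_i}\Big)\Big(\sum_i\lambda^{-2H_i}\Big)$$
lies between $\lambda^{2\,\mathrm{osc}(w)}$ and $n^2\lambda^{2\,\mathrm{osc}(w)}$. Let $F'$ be the product of all these tori, and let the labels act trivially on the last factor $T^2$. ∎

A *program* is a counter automaton with a start vertex, an end vertex and an input counter $J\neq H$, subject to the following conditions. Start with $J=j$ and all other counters zero.

* If $j<0$, there is no valid path from the start to the end.
* If $j\ge0$, there is at most one. It restores the initial values, and its length $T(j)$ is at least $j$.

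Let $H(j)$ be the oscillation of $H$ along this path. Put $T(j)=\infty$ if there is no such path.

**Theorem 6.3.** *For every program, and every $\lambda$ as above, there is a symplectomorphism $\psi$ of a closed aspherical symplectic manifold with the following property. If no $j$ satisfies $T(j)\le n-2$, then $\psi^n$ has no fixed points. Otherwise,*
$$\lambda^{2m(n)}\le\dim HF^*(\psi^n)\le Cn^C\lambda^{2m(n)},\qquad m(n)=\max\{H(j):T(j)\le n-2\}.$$

*Proof.* Add counters $\Theta,Z,Z'$, and let every arrow of the program add $1$ to $\Theta$. Return from the end vertex to the start through three new vertices, using in order:

* an arrow which does nothing;
* a loop subtracting $1$ from $\Theta$, then an arrow testing $\Theta$;
* a loop moving a unit from $Z$ to $Z'$, then an arrow testing $Z$;
* a loop moving a unit from $Z'$ to $Z$, then an arrow testing all counters except $J$ and $Z$.

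A closed path which avoids the last arrow either stays in the program or repeats one new loop. It changes some counter, so it is not feasible.

Cut any other feasible path at the last arrow. Each piece is determined by the values $J=j\ge0$ and $Z=z\ge0$ at its beginning. It restores these values, and has length $2(T(j)+z+2)$. So the feasible paths are the rotations of the powers of these pieces.

There are at most $2n^3$ feasible paths of length $2n$. The values of $j$ which occur among them are exactly those with $T(j)\le n-2$. Apply Propositions 6.1 and 6.2, and take $\psi=\phi^2$. ∎

*Proof of Theorem 1.3.* We build programs from three operations. All the counters involved are nonnegative at the ends of these operations.

To *move* a counter $X$, use a loop which subtracts $1$ from $X$ and adds $1$ to some (possibly no) other counters, followed by an arrow testing $X$. There is exactly one valid passage if $X\ge0$, and none otherwise. Moving $X$ to an auxiliary counter and back therefore checks that $X\geq0$, and can also make copies of $X$. Every program will begin by doing this to $J$.

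To *repeat* a procedure $X$ times, insert it in the loop of a move from $X$ to an auxiliary counter, and then move the counter back. The procedure must not alter these two counters. If it only adds a constant to a counter, or does nothing, the repetition takes $2X+2$ steps.

The instruction "if $X=0$ go here, otherwise subtract $1$ and go there" has two branches. The first is a test of $X$. The second is a subtraction followed by the check that $X\ge0$. So programs can simulate register machines, and hence compute every computable function [Min].

**1)** Let $h_0$ be the given number. Choose $\lambda$ with $h_0<\frac12\log\lambda$; the matrices $\left(\begin{smallmatrix}k^2+1&k\\k&1\end{smallmatrix}\right)$ give arbitrarily large $\lambda$. Since $\log\lambda$ is computable, there are computable sequences of integers $a_j\ge0$ and $b_j>j$ with
$$\limsup_j\frac{a_j}{3a_j+2b_j}=\frac{h_0}{2\log\lambda}.$$

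On input $j$, compute $a_j$ and $b_j$ into two counters, while a further counter records the number $y$ of steps taken. Then repeat the following $y$ times: add $1$ to $H$, $a_j$ times, and then do nothing, $b_j$ times. Finally empty all the counters except $J$. This gives
$$H(j)=a_jy,\qquad T(j)=(3a_j+2b_j+O(1))\,y.$$
By Theorem 6.3, $h(\psi)=2\log\lambda\cdot\limsup H(j)/T(j)=h_0$.

**2)** Write $\alpha=p/q$. Make enough copies of $j$. Add $1$ to $H$ inside $p$ nested repetitions, each $j$ times. Then run $q$ such nested repetitions doing nothing, and empty all the counters except $J$. We get $H(j)=j^p$ and $T(j)\asymp j^q$. Hence $m(n)\asymp n^\alpha$.

**3)** Run the given machine from empty registers. If it halts, add $1$ to $H$, $j$ times, and empty all the counters except $J$. Either $T(j)=\infty$ for every $j$, or $H(j)=j$ and $T(j)=O(j+1)$. Theorem 6.3 gives the two alternatives. The manifold and the map are described by a graph, integer matrices, and translations by multiples of $\sqrt2$, all of which are obtained effectively from the machine. ∎

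**Example 6.4.** Let $F=T^2$, and let $\mathcal D$ have one vertex and four loops, labelled by the translations $\pm(\sqrt2,0)$ and $\pm(0,\sqrt2)$. Proposition 6.1 gives a symplectomorphism of a twisted symplectic form on $\Sigma_9\times T^2$ with
$$\dim HF^*(\phi^{2n})=4\binom{2n}n^2,\qquad HF^*(\phi^{2n+1})=0.$$

**Remark 6.5.** The two constructions have different scope. The maps in Theorem 1.3 are not monotone: a generic translation of the factor $T^2$ removes all their periodic points. We do not know whether a monotone map can have intermediate growth. Theorem 1.2 uses the fundamental group of $M$ throughout, and it does not decide the corresponding question for twists along Lagrangian spheres in simply connected manifolds.
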